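\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Oscillatory integrals under smooth perturbations]
{Uniform estimates for two-dimensional oscillatory integrals under smooth perturbations, and counterexamples in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a smooth, finite type function of two variables. Ikromov and M\"uller estimated the oscillatory integrals whose phases are linear perturbations of $\phi$. We prove the same estimate for all perturbations which are small in $C^N$, where $N$ is an explicit function of the height of $\phi$. This is the smooth version of Karpushkin's theorem anticipated by M\"uller, and its exponents are sharp for every $\phi$. It yields uniform Fourier decay for hypersurfaces of any dimension with at most two vanishing principal curvatures. With three or more, stability can fail even for linear perturbations. Our examples also disprove, in $\RR^6$ and all higher dimensions, the conjecture of Iosevich and Sawyer that maximal averages are governed by a hyperplane integrability condition.
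\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article strengthens the uniform estimate of Ikromov and M\"uller \cite[Theorem 1.1]{IM} for two-dimensional oscillatory integrals, and examines how far it extends to higher dimensions.

Throughout, $\phi$ is a smooth real function near the origin of $\RR^n$ with $\phi(0)=0$ and $\nabla\phi(0)=0$. The Fourier transforms of smooth measures carried by its graph have the form
$$
J(\xi):=\int_{\RR^n}e^{i(\xi_{n+1}\phi(x)+\xi'\cdot x)}\eta(x)\,dx,\qquad \xi=(\xi',\xi_{n+1})\in\RR^n\times\RR .
$$

We begin with $n=2$ and recall some notions from \cite{Va,IM-ada,IM}. Suppose that $\phi$ is of \emph{finite type}, i.e., has a non-zero Taylor series. Its \emph{Newton polyhedron} in local coordinates $y$ is the convex hull of the quadrants $\alpha+\RR_+^2$ with $\partial_y^\alpha\phi(0)\ne0$. The boundary of this polyhedron meets the diagonal in a point $(d_y,d_y)$, and the smallest face containing this point is the \emph{principal face}. The \emph{height} is $h=h(\phi):=\sup_y d_y\geq1$, and $y$ is \emph{adapted} if $d_y=h$. \emph{Varchenko's exponent} $\nu=\nu(\phi)$ equals $1$ if $h\ge2$ and the principal face is a vertex in some adapted coordinate system. Otherwise it equals $0$. The theorem of Ikromov and M\"uller states that
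\begin{equation}\label{IMest}
|J(\xi)|\le C\|\eta\|_{C^3}(\log(2+|\xi|))^\nu(1+|\xi|)^{-1/h}
\end{equation}
whenever $\eta$ is supported close enough to the origin.

Estimate \eqref{IMest} concerns linear perturbations of $\phi$. Our main result allows arbitrary ones. Put
\begin{equation}\label{NM}
k:=\lfloor h\rfloor,\qquad
N:=\max\Big\{3,\Big\lceil\frac{h(k+1)}{k+1-h}\Big\rceil\Big\},\qquad
M:=\begin{cases}1,&h>1,\\2,&h=1.\end{cases}
\end{equation}

\begin{thm}\label{main}
Let $\phi$ be a smooth, finite type function of two variables as above. There are a neighborhood $\Omega$ of the origin and constants $\delta,C>0$ such that
\begin{equation}\label{mainest}
\Big|\int_{\RR^2}e^{i\la(\phi(x)+w(x))}\eta(x)\,dx\Big|
\le C\|\eta\|_{C^M}(\log(2+|\la|))^{\nu}(1+|\la|)^{-1/h}
\end{equation}
for all $\la\in\RR$, all $\eta\in C_0^M(\Omega)$, and all real $w\in C^N(\RR^2)$ with $\|w\|_{C^N}<\delta$.
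\end{thm}

\begin{remarks}
(a) For analytic $\phi$, and perturbations which are small in an analytic norm, this is Karpushkin's theorem \cite{Ka}. M\"uller \cite[\S3]{Mu} expected it to remain true for smooth phases and smooth perturbations. That was known for $h<2$ (Duistermaat \cite{Du}), for $h=2$ when the principal part has an isolated critical point (Colin de Verdi\`ere \cite{CdV}), and for singularities of type $D_\infty$ (Ikromov and Safarov \cite{IkS}). Quartic phases are treated in \cite{RSK}. Greenblatt \cite{G1} studied the asymptotics for $\phi+tw$ with $t$ fixed.

(b) Theorem \ref{main} contains \eqref{IMest}, with $C^M$ in place of $C^3$. Take $w(x)=\xi'\cdot x/\xi_3$ near the origin if $|\xi'|/|\xi_3|$ is small, and integrate by parts otherwise.

(c) The proof uses none of these results. Rescaling according to the size of the lower order terms is an idea from \cite{Du,CdV,Ka}, and our coordinates come from a variant of Varchenko's algorithm \cite{Va,IM-ada}. The main step is an inequality derived from the invariants of binary forms (Lemma \ref{inv}). It controls the height and the logarithm, and it makes the induction terminate. Bounds for one-dimensional integrals by polynomials in the coefficients were applied to stability questions before by Phong, Stein and Sturm \cite{PSS}.
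\end{remarks}

Estimate \eqref{IMest} need not be sharp if the principal face is unbounded in adapted coordinates \cite[Remarks 1.4]{IM}. For \eqref{mainest} there is no such exception, and the value of $N$ cannot be lowered in general.

\begin{thm}\label{sharp}
{\rm(a)} For every $\phi$ as in Theorem \ref{main}, every neighborhood $\Omega$ of $0$ and every $\delta>0$, there are a smooth $w$ with $\|w\|_{C^N}<\delta$ and an $\eta\in C_0^\infty(\Omega)$ such that
$$
\limsup_{\la\to+\infty}\frac{\la^{1/h}}{(\log\la)^\nu}\Big|\int e^{i\la(\phi+w)}\eta\,dx\Big|>0 .
$$

{\rm(b)} Let $\phi=x_2^m+x_1^l$, with $m\ge2$ and $l\ge\max\{3,m(m-1)\}$. Then Theorem \ref{main} fails if $N$ is replaced by $N-1$. These examples include every integer height $h\ge2$.
\end{thm}

We turn to higher dimensions. Suppose that at most two principal curvatures of the graph of $\phi$ vanish at the origin. After a linear change of variables, $x=(x',x'')\in\RR^2\times\RR^{n-2}$ and $D^2_{x''}\phi(0)$ is invertible. Let $x''=X(x')$ be the local solution of $\nabla_{x''}\phi=0$, and put $\phi_0(x'):=\phi(x',X(x'))$. Linear perturbations of $\phi$ induce non-linear perturbations of $\phi_0$, to which Theorem \ref{main} applies.

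\begin{cor}\label{corank}
If $\phi_0$ is of finite type, then for all smooth $\eta$ supported close enough to the origin,
$$
|J(\xi)|\le C_\eta(\log(2+|\xi|))^{\nu(\phi_0)}(1+|\xi|)^{-\frac{n-2}2-\frac1{h(\phi_0)}},\qquad\xi\in\RR^{n+1}.
$$
\end{cor}

Varchenko \cite{Va} showed that stability under arbitrary perturbations fails in three variables. One might still hope that, as in \eqref{IMest}, the decay of $J$ in the normal direction always persists under linear perturbations. The next two theorems show that this is false for every $n\ge3$.

\begin{thm}\label{three}
Let $\omega\ge1$ be a function with $\omega(\la)=o(\log\la)$ as $\la\to\infty$. There is a smooth $\psi$, flat at $0$, such that for $\phi=x_3(x_1^2+x_2^2)+\psi(x_3)$ and every smooth $\eta$ supported in the unit ball, $J(0,\la)=O(\la^{-1})$, whereas
$$
\limsup_{\la\to+\infty}\frac{\la}{\omega(\la)}\sup_{|\xi'|\le\la}|J(\xi',\la)|=\infty\qquad\text{if }\eta(0)\ne0 .
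$$
\end{thm}

\begin{thm}\label{poly}
For every $n\ge4$ there are a polynomial $\phi\ge0$ on $\RR^n$, vanishing only at $0$, and numbers $h_1>h>n-3$ with the following properties.
\begin{enumerate}
\item[(a)] $|\{\phi\le\ve\}|=c\,\ve^{1/h}$, and $J(0,\la)=O(|\la|^{-1/h})$ for every $\eta\in C_0^\infty(\RR^n)$.
\item[(b)] If $\eta\ge0$ and $\eta(0)>0$, then the estimate $J(\xi)=O(|\xi|^{-\gamma})$ is false for every $\gamma>1/h_1$.
\end{enumerate}
\end{thm}

These polynomials have an application to the maximal operator
$$
\M f(X):=\sup_{t>0}\Big|\int_{\RR^n} f\big(X-t(x,1+\phi(x))\big)\eta(x)\,dx\Big|
$$
associated with the graph $S$ of $1+\phi$. Iosevich and Sawyer \cite{IoS1,IoS2} showed that $L^p$-boundedness of such operators forces $\dist(\cdot,H)^{-1/p}\in L^1_{\rm loc}(S)$ for every hyperplane $H$ missing the origin. They conjectured that this condition is also sufficient when $p>2$ (see \cite[Conjecture 1]{G2}).

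\begin{cor}\label{maximal}
For $n\ge5$, the polynomial in Theorem \ref{poly} can be chosen so that the following holds whenever $h<p<h_1$; note that then $p>2$. The function $\dist(\cdot,H)^{-1/p}$ is locally integrable on $S$ for every affine hyperplane $H$, but $\M$ is unbounded on $L^p(\RR^{n+1})$ for every $\eta\ge0$ with $\eta(0)>0$.
\end{cor}

For $n=5$ one may take
$$
\phi(x)=\Big(\sum_{j=2}^5(x_j-x_1^j)^2-x_1^{12}\Big)^6+x_1^{72},\qquad h=\frac{72}{25},\qquad h_1=\frac{219}{76}.
$$

\begin{remarks}
(a) Greenblatt \cite[Theorem 1.3]{G2} proved the analogue of \eqref{IMest} for analytic $\phi$ in $n$ variables whose sublevel sets have measure comparable to $\ve^{1/h}|\log\ve|^\nu$ with $h>n+1$. He asked whether this threshold can be improved. By Theorem \ref{poly}, it cannot be lowered to $n-3$.

(b) The Iosevich--Sawyer conjecture holds for analytic surfaces in $\RR^3$ whose tangent planes miss the origin \cite{IKM}. Ikromov and Toshpulatov \cite{IT} proved it, together with the analogue of \eqref{IMest}, for polynomial graphs in $\RR^4$ with identically vanishing Gaussian curvature.

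(c) Theorem \ref{three} rests on the unboundedness of Hilbert transforms along certain flat even curves; compare \cite{NVWW}. Theorem \ref{poly} uses Varchenko's device of a sum of squares which acquires real zeros. We realize such a deformation by linear functions, by bending a coordinate axis into the moment curve.

(d) We do not decide whether linear perturbations can worsen the decay for \emph{analytic} $\phi$ in three variables with $D^2\phi(0)=0$. The exact threshold in (a) also remains open, as does the Iosevich--Sawyer conjecture for analytic hypersurfaces in $\RR^4$ and $\RR^5$.
\end{remarks}

\section{Uniform estimates for smooth perturbations in two variables}

In this section we prove Theorem \ref{main}. The number $h=h(\phi)$, and with it $k,N,M$, stays fixed throughout, also when other functions are considered.

\subsection{Weighted orders and frames}

For $s\ge1$ put $|\alpha|_s:=\alpha_1+s\alpha_2$. If $g$ is smooth near $p$ and $y$ is a smooth coordinate system centered at $p$, let
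$$
\ord_s(g;y):=\min\{|\alpha|_s:\alpha\ne0,\ \partial_y^\alpha g(p)\ne0\}.
$$
The Taylor terms of this weighted degree form the \emph{$s$-principal part} of $g$. By Taylor's formula, $\ord_s(g;y)\ge e$ if and only if $g-g(p)=O(t^e)$, as $t\to0$, on the boxes
$$
R_t:=\{|y_1|<t,\ |y_2|<t^s\}.
$$
We call $\ord_1(g;y)$, which is independent of $y$, the \emph{order} of $g$ at $p$.

Let $\K$ be the class of germs $g$ such that
$$
\ord_s(g;y)\le h(1+s)\qquad\text{for all $y$ and all }s\ge1 .
$$
Since $(d_y,d_y)$ lies in the Newton polyhedron and $d_y\le h$, we have $\phi\in\K$.

Let $g\in\K$, let $e:=\ord_s(g;y)$, and let $P$ be the $s$-principal part of $g$. We call $(y,s)$ a \emph{frame} for $g$, of \emph{type} $(e,s)$, if
\begin{enumerate}
\item[(F1)] $B:=\deg_{y_2}P\ge k+1$;
\item[(F2)] $P$ vanishes to order at most $k$ at each of its zeros in $\RR^2\setminus\{0\}$.
\end{enumerate}
By Euler's relation, every critical point of $P$ is a zero of $P$. So (F2) says that $P$ has order at most $k$ at every point other than $0$. A frame is \emph{critical} if $h\ge2$, $e=h(1+s)$, and $P$ vanishes to order exactly $h$ at some point of $\RR^2\setminus\{0\}$.

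Condition (F1) alone gives $(k+1)s\le Bs\le e\le h(1+s)$, and hence
\begin{equation}\label{bounds}
B\le\frac es\le2h,\qquad s\le\frac h{k+1-h},\qquad e\le N.
\end{equation}
The principal part of a frame is not a monomial, by (F1) and (F2). Therefore $s$ is a fraction with denominator at most $B$, and \emph{only finitely many types occur}. We order them by their \emph{rank}
$$
\rk(e,s):=e-\theta_*(1+s),\qquad \theta_*:=\tfrac12(h+k+1).
$$
The following lemma is proved in the Appendix.

\begin{lemma}\label{frames}
Let $g\in\K$.
\begin{enumerate}
\item[(a)] If the order of $g$ exceeds $k$, then $g$ has a frame.
\item[(b)] If $g$ has a critical frame, then its order exceeds $h$, and there are coordinates $z$ and an open interval $I\subset(1,\infty)$ such that $\ord_\si(g;z)=h(1+\si)$ for all $\si\in I$.
\end{enumerate}
\end{lemma}

The identity in (b) means that, for $\si\in I$, the $\si$-principal part is a multiple of $z_1^hz_2^h$. Thus $(h,h)$ is a vertex of the Newton polyhedron. In particular,
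\begin{equation}\label{nuone}
\text{if $\phi$ has a critical frame, then }\nu(\phi)=1 .
\end{equation}

\subsection{Lower order deformations of the principal part}

Fix a frame of type $(e,s)$. Denote its coordinates by $x$ and its principal part by $P$. Let $\delta_rx:=(rx_1,r^sx_2)$, and let $\Gamma$ be the finite-dimensional Lie group of the maps
$$
\gamma(x)=(x_1+a,\;x_2+q(x_1)),\qquad a\in\RR,\quad q\in\RR[x_1],\quad\deg q<s .
$$
These maps preserve area, and $\delta_r\gamma\delta_r^{-1}\to{\rm id}$ in $\Gamma$ as $r\to0$. For $f$ of class $C^N$ near $0$, we measure the terms of weighted degree less than $e$ by
$$
\rho(f):=\max_{0<|\alpha|_s<e}|\partial^\alpha f(0)|^{1/(e-|\alpha|_s)} .
$$
Then $\rho$ is continuous on $C^N$, and $\rho(r^{-e}f\circ\delta_r)=\rho(f)/r$.

\begin{prop}\label{deform}
Let $G=P+L$, where $L$ is a real polynomial all of whose terms have weighted degree $|\alpha|_s<e$. Let $p\in\RR^2$.
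\begin{enumerate}
\item[(a)] The germ of $G$ at $p$ belongs to $\K$.
\item[(b)] If this germ has a frame of type $(e',s')$, then either $\rk(e',s')<\rk(e,s)$, or $\rho(G\circ\gamma)=0$ for some $\gamma\in\Gamma$ with $\gamma(0)=p$.
\item[(c)] If the given frame is not critical, then this germ has no critical frame.
\end{enumerate}
\end{prop}

Translations and the addition of constants preserve the form of $G$. We therefore assume that $p=0$ and $G(0)=0$. Call $\theta$ \emph{admissible} if
$$
\tfrac12\deg_{x_2}G\le\theta\le B
$$
and no complex root of $P(1,\cdot)$ has multiplicity greater than $\theta$.

Every $\theta\in[h,k+1]$ is admissible. Indeed, $\deg_{x_2}G\le e/s\le2h$. Non-real roots come in conjugate pairs, so they have multiplicity at most $B/2\le h$. By homogeneity, the multiplicity of a real root $z$ is the order of vanishing of $P$ at $(1,z)$, which is at most $k$.

\begin{lemma}\label{inv}
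Let $y$ be any coordinate system at $0$, let $\si\ge1$, and put $E:=\ord_\si(G;y)$ and $b:=\ord_\si(x_1;y)\ge1$. Then, for every admissible $\theta$,
\begin{equation}\label{key}
E-\theta(1+\si)\le b\,\big(e-\theta(1+s)\big).
\end{equation}
\end{lemma}

\begin{proof}
We use Hilbert's theorem on null forms (\cite{Hi}; see also \cite[Ch.~4, \S1]{MFK}). Regard a polynomial $u$ of degree at most $D$ as a binary form of degree $D$, with a root of multiplicity $D-\deg u$ at infinity. If no root of $u$ has multiplicity greater than $D/2$, then there is an $SL_2$-invariant polynomial $\mathcal I$ in the coefficients of such forms, homogeneous of some degree $d\ge1$, with $\mathcal I(u)\ne0$. Invariance implies that, for every form $v$ of degree $D$,
\begin{equation}\label{weight}
\mathcal I\big(v(z_0+r\,\cdot)\big)=r^{dD/2}\,\mathcal I(v),\qquad z_0\in\RR,\ r>0 .
\end{equation}

The admissible $\theta$ form a closed interval with rational endpoints, so we may assume that $\theta$ is rational. Choose an integer $m\ge1$ such that $D:=2m\theta$ is an integer. The finite roots of $u:=P(1,\cdot)^m$ have multiplicity at most $D/2$. The root at infinity has multiplicity $D-mB\le D/2$. Choose $\mathcal I$ with $\mathcal I(u)\ne0$. Since $m\deg_{x_2}G\le D$, we can form the polynomial
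$$
\Delta(x_1):=\mathcal I\big(G(x_1,\cdot)^m\big).
$$
As $x_1\to+\infty$ we have $x_1^{-e}G(x_1,x_1^s\,\cdot)\to P(1,\cdot)$. Hence, by \eqref{weight},
$$
x_1^{-dm(e-\theta s)}\Delta(x_1)\to\mathcal I(u)\ne0.
$$
So $\Delta$ has degree exactly $dm(e-\theta s)$. Its order of vanishing at $0$ is at most its degree, and therefore
$$
|\Delta(x_1)|\ge c\,|x_1|^{dm(e-\theta s)}\qquad\text{for small }|x_1| .
$$

Suppose that $|x_1|$ is small and that $|G(x_1,\cdot)|\le\ve$ on a set of measure at least $r$. A sublevel set of a polynomial of bounded degree is a union of boundedly many intervals. So the same bound holds on an interval $[z_0,z_0+cr]$. The coefficients of $G(x_1,z_0+cr\,\cdot)^m$ are then $O(\ve^m)$, and \eqref{weight} gives $r^{dm\theta}|\Delta(x_1)|\le C\ve^{dm}$. Thus
\begin{equation}\label{slice}
r^\theta|x_1|^{e-\theta s}\le C\ve .
\end{equation}

Now consider the box $R_t=\{|y_1|<t,\ |y_2|<t^\si\}$, on which $|G|\le Ct^E$. Viewing $x_1$ as a function of $y$, we see that $t^{-b}x_1(ty_1,t^\si y_2)$ converges uniformly on $[-1,1]^2$ to a non-zero polynomial as $t\to0$. Hence $ct^b\le|x_1|\le Ct^b$ on a subset of $R_t$ of area at least $ct^{1+\si}$. By Fubini's theorem, for some $x_1$ in this range the corresponding vertical slice of $R_t$ has measure at least $ct^{1+\si-b}$. Then \eqref{slice} gives
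$$
t^{\theta(1+\si-b)+b(e-\theta s)}\le Ct^E .
$$
Letting $t\to0$, we obtain \eqref{key}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{deform}]
(a) Take $\theta=h$ in \eqref{key} and use $e\le h(1+s)$.

\smallskip
(b) Let $(y,s')$ be the frame of $G$, and let $b:=\ord_{s'}(x_1;y)$. Put $\Lambda(\theta):=e-\theta(1+s)$ and $\Lambda'(\theta):=e'-\theta(1+s')$. On $[h,k+1]$ we have $\Lambda\le0$, so \eqref{key} gives
$$
\Lambda'\le b\Lambda\le\Lambda .
$$
Suppose that the rank does not decrease. Then equality holds at $\theta_*$. Since $\Lambda(\theta_*)<0$, we get $b=1$. Moreover, the affine function $\Lambda'-\Lambda$ is non-positive on $[h,k+1]$ and vanishes at the midpoint. It therefore vanishes identically, i.e., $(e',s')=(e,s)$.

If $s=1$, then $G$ has order $e$, and so $\rho(G)=0$. If $s>1$, then $b=1$ means that $\partial x_1/\partial y_1(0)\ne0$. The curve $y_2=0$ is then a graph $x_2=\psi(x_1)$, and $|y_2|\le C|x_2-\psi(x_1)|$. Let $q$ consist of the Taylor terms of $\psi$ of degree less than $s$. The map $\gamma(x):=(x_1,x_2+q(x_1))$ sends the box $R_t$ for the coordinates $x$ into the box $R_{Ct}$ for the coordinates $y$. Hence $\ord_s(G\circ\gamma;x)\ge e$, i.e., $\rho(G\circ\gamma)=0$.

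\smallskip
(c) Suppose that $G$ has a critical frame. Then $h=k\ge2$. Let $z$ and $I$ be as in Lemma \ref{frames}(b). Inequality \eqref{key} with $y=z$, $\si\in I$ and $\theta=h$ forces $e=h(1+s)$. Since the given frame is not critical, $P$ vanishes to order at most $h-1$ at its real zeros other than $0$.

\smallskip
\emph{Case 1: $s>1$.} Now $\deg_{x_2}G\le e/s<2h$, so both values $\theta=h\pm\frac12$ are admissible. For these values, \eqref{key} gives two opposite inequalities, which combine to
$$
1+\si=(1+s)\ord_\si(x_1;z)\qquad\text{for all }\si\in I .
$$
On a subinterval of $I$ we have $\ord_\si(x_1;z)=\alpha_1+\si\alpha_2$ for a fixed $\alpha\in\NN^2$. Then $(1+s)\alpha_1=1$, which is impossible.

\smallskip
\emph{Case 2: $s=1$.} Here $G$ is a polynomial of degree $2h$ with leading form $P$. After a linear change of the variables $x$, the curve $z_2=0$ is a graph $x_2=\psi(x_1)$, where $\psi$ vanishes at $0$ to some order $a$ with $2\le a\le\infty$. We may assume that $z=(x_1,x_2-\psi(x_1))$, because the boxes for these two coordinate systems are comparable. Fix $\si\in I$.

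If $a\ge\si$, the boxes for $x$ and $z$ are comparable too, so that $\ord_\si(G;x)=h(1+\si)$. Every exponent $\alpha$ occurring in $P$ then satisfies $\alpha_1+\alpha_2=2h$ and $\alpha_1+\si\alpha_2\ge h(1+\si)$. Hence $\alpha_2\ge h$. So $P$ vanishes to order at least $h$ at $(1,0)$, a contradiction.

If $a<\si$, let $z^\alpha$ occur in the $a$-principal part of $G$ in the coordinates $z$. Since $z_1^hz_2^h$ occurs in the Taylor series of $G$, we have
$$
\alpha_1+a\alpha_2\le h(1+a),\qquad\alpha_1+\si\alpha_2\ge h(1+\si).
$$
Thus $\alpha_2\ge h$. Consequently, the $a$-principal part of $G$ in the coordinates $x$ is divisible by $(x_2-cx_1^a)^h$ for some $c\ne0$. Being a sum of terms of $G$, it has degree at most $2h$. So $a=2$, and this principal part is a constant multiple of $(x_2-cx_1^2)^h$. But then $x_2^h$ occurs in $G$, whereas the order of $G$ exceeds $h$ by Lemma \ref{frames}(b).
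\end{proof}

\subsection{Preliminary reductions}

For $\nu\in\{0,1\}$ put
$$
W_\nu(\la):=(\log(2+|\la|))^\nu(1+|\la|)^{-1/h}.
$$
We say that $g$ is \emph{$\nu$-stable} at $p$ if there are a neighborhood $U$ of $p$ and $\delta,C>0$ such that
\begin{equation}\label{stable}
\Big|\int e^{i\la(g+w)}\eta\,dx\Big|\le C\|\eta\|_{C^M}W_\nu(\la)
\end{equation}
for all $\la\in\RR$, all $\eta\in C_0^M(U)$, and all real $w$ with $\|w\|_{C^N}<\delta$. This property is unaffected by smooth changes of coordinates, and by replacing $g$ with $cg+c'$, $c>0$.

If $g$ is $\nu$-stable at every point of a compact set, a partition of unity gives \eqref{stable} for all $\eta$ supported in that set. By using a cut-off function, we see that $w$ need only be defined and small on a fixed neighborhood of the set.

Suppose that $g$ has order $\mu\le k$ at $p$. Then \eqref{stable} holds even with $W_\nu(\la)$ replaced by $(1+|\la|)^{-\beta(\mu)}$, where
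\begin{equation}\label{beta}
\beta(1):=M,\qquad\beta(\mu):=1/\mu\quad(\mu\ge2).
\end{equation}
For $\mu=1$, integrate by parts $M$ times. For $\mu\ge2$, apply van der Corput's lemma \cite[Ch.~VIII, \S1.2]{St} in a direction $v$ with $\partial_v^\mu g(p)\ne0$. Both arguments are uniform in $w$, since $N\ge\max\{3,k\}$. Note that $\beta(\mu)\ge1/h$, with equality only if $\mu=h\ge2$.

In view of this observation, Lemma \ref{frames}(a) and \eqref{nuone}, Theorem \ref{main} follows from the next proposition.

\begin{prop}\label{induct}
Let $g\in\K$ have a frame. Put $\nu:=1$ if this frame is critical, and $\nu:=0$ otherwise. Then $g$ is $\nu$-stable.
\end{prop}

There are only finitely many types, so we may argue by induction on the rank. Fix a frame $(x,s)$ of type $(e,s)$ with principal part $P$, and assume the proposition for all frames of smaller rank, if there are any. Write $Q_a:=[-a,a]^2$ and
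$$
f^r:=r^{-e}\big(f\circ\delta_r-f(0)\big),\qquad0<r\le1 .
$$
As $r\to0$, $g^r\to P$ in $C^N$ on compact sets. It therefore suffices to show that $P$ is $\nu$-stable at $0$.

Suppose that it is not. Then there are real functions $f_j\to P$ in $C^N$, amplitudes $\eta_j$ bounded in $C^M$ whose supports shrink to $0$, and numbers $\la_j\ge0$ such that
\begin{equation}\label{contra}
W_\nu(\la_j)^{-1}\Big|\int e^{i\la_jf_j}\eta_j\,dx\Big|\to\infty .
\end{equation}
We shall show that the left-hand side is bounded along a subsequence.

We first normalize the $f_j$ by means of $\Gamma$. Observe that
\begin{equation}\label{rigid}
\rho(P\circ\gamma)=0\quad\text{only if}\quad\gamma={\rm id}.
\end{equation}
Indeed, if $\rho(P\circ\gamma)=0$, then $P$ has order at least $e/s\ge B>k$ at $\gamma(0)$. So $\gamma(0)=0$ by (F2), and $\gamma(x)=(x_1,x_2+q(x_1))$. If $q$ had a non-zero term of degree $i<s$, then $P\circ\gamma$ would contain the monomial $x_1^{e-Bs+i}x_2^{B-1}$. Its weighted degree $e-s+i$ lies strictly between $0$ and $e$, which is impossible.

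Let $\gamma_j$ minimize $\rho(f_j\circ\gamma)$ over a fixed compact neighborhood of the identity in $\Gamma$. The minimum $\rho_j$ is at most $\rho(f_j)$, so it tends to $0$. Hence $\gamma_j\to{\rm id}$ by \eqref{rigid}. Replace $f_j$ and $\eta_j$ by $f_j\circ\gamma_j$ and $\eta_j\circ\gamma_j$; this does not change the integral in \eqref{contra}. Then $f_j\to P$ in $C^N(Q_3)$. For large $j$ we have $\supp\eta_j\subset Q_1$ and
\begin{equation}\label{minimal}
\rho(f_j\circ\gamma)\ge\rho(f_j)=\rho_j\quad\text{for all $\gamma$ in a fixed neighborhood of id.}
\end{equation}

Let $L_j^r$ be the sum of the Taylor terms of $f_j^r$ with $0<|\alpha|_s<e$. Then
\begin{equation}\label{scale}
\|f_j^r-P-L_j^r\|_{C^N(Q_3)}\le C\|f_j-P\|_{C^N(Q_3)}\qquad(0<r\le1).
\end{equation}
To see this, note that the function on the left equals $r^{-e}v\circ\delta_r$, where $v:=f_j-f_j(0)-P-L_j^1$. Its derivatives with $|\alpha|_s<e$ vanish at $0$. Those with $|\alpha|_s\ge e$ carry the factor $r^{|\alpha|_s-e}\le1$. The latter include all derivatives of order $N$, because $N\ge e$ by \eqref{bounds}. Taylor's formula now gives \eqref{scale}. Moreover,
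\begin{equation}\label{low}
|\partial^\alpha L_j^r(0)|\le(\rho_j/r)^{e-|\alpha|_s}\qquad(0<|\alpha|_s<e).
\end{equation}

Choose $\chi\in C_0^\infty(Q_2)$ with $\chi=1$ on $Q_1$, and put $\chi_1:=\chi-\chi\circ\delta_2$. This function vanishes near $0$. Let $A$ be a large constant, to be fixed below. Let $l_j$ be the largest integer with $2^{-l_j}\ge A\rho_j$, and put $l_j:=\infty$ if $\rho_j=0$. Then $l_j\to\infty$, and
\begin{equation}\label{partition}
\eta_j=\sum_{0\le l<l_j}\eta_j\cdot(\chi_1\circ\delta_{2^l})+\eta_j\cdot(\chi\circ\delta_{2^{l_j}})
\end{equation}
away from the origin. The last term is absent if $l_j=\infty$.

\subsection{The contribution of the annuli}

Let $\mu\le k$ be the largest order of $P$ at points other than $0$, and let $\beta:=\beta(\mu)$ be as in \eqref{beta}. By compactness, there is an $\ve_0>0$ such that decay of order $(1+|\la|)^{-\beta}$ holds uniformly for amplitudes supported in $\supp\chi_1$ and for phases within $\ve_0$ of $P$ in $C^N(Q_3)$.

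By \eqref{scale} and \eqref{low}, we can fix $A$ so that $f_j^r$ is such a phase whenever $j$ is large and $A\rho_j\le r\le1$. Write $\la=\la_j$. After the substitution $x\mapsto\delta_{2^{-l}}x$, the $l$-th term of \eqref{partition} contributes at most
$$
C\,2^{-l(1+s)}(1+2^{-le}\la)^{-\beta}.
$$
For $\la\le2$ the sum over $l$ is bounded. For $\la>2$ put $u_l:=2^{-le}\la$. The sum is then at most
$$
C\la^{-1/h}\sum_{l\ge0}2^{-l(1+s-e/h)}\,u_l^{1/h}(1+u_l)^{-\beta}.
$$
Recall that $e\le h(1+s)$ and $\beta\ge1/h$. If either inequality is strict, the last series is bounded independently of $\la$. Otherwise the frame is critical, and the series is $O(\log\la)$. In all cases the annuli contribute $O(W_\nu(\la_j))$.

\subsection{The contribution of the innermost domain}

If $\rho_j=0$ for infinitely many $j$, we have already contradicted \eqref{contra}. Assume then that $\rho_j>0$, and put $r_j:=2^{-l_j}$. Thus $A\rho_j\le r_j<2A\rho_j$ and $r_j\to0$. By \eqref{scale} and \eqref{low}, after passing to a subsequence,
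$$
F_j:=f_j^{r_j}\longrightarrow G=P+L\quad\text{in }C^N(Q_3),
$$
with $L$ as in Proposition \ref{deform}.

Let $\gamma\in\Gamma$ with $\gamma(0)\in Q_2$. Since $\delta_{r_j}\gamma\delta_{r_j}^{-1}\to{\rm id}$, \eqref{minimal} gives, for large $j$,
$$
\rho(F_j\circ\gamma)=\frac{\rho(f_j\circ\delta_{r_j}\gamma\delta_{r_j}^{-1})}{r_j}\ge\frac{\rho_j}{r_j}\ge\frac1{2A}.
$$
Hence $\rho(G\circ\gamma)>0$. This excludes the second alternative in Proposition \ref{deform}(b) at every $p\in Q_2$.

By Proposition \ref{deform} and Lemma \ref{frames}(a), at each such $p$ either $G$ has order at most $k$, or it has a frame of smaller rank. In the second case that frame can be critical only if $\nu=1$. By the induction hypothesis, $G$ is therefore $\nu$-stable at every point of $Q_2$.

So \eqref{stable} applies to the phases $F_j$ and the amplitudes $(\eta_j\circ\delta_{r_j})\chi$, uniformly for large $j$. Since $1+s\ge e/h$, the last term of \eqref{partition} contributes at most
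$$
Cr_j^{1+s}W_\nu(r_j^e\la_j)\le C(\log(2+\la_j))^\nu(r_j^{-e}+\la_j)^{-1/h}\le CW_\nu(\la_j).
$$
This contradicts \eqref{contra}. Proposition \ref{induct} and Theorem \ref{main} are proved. \qed

\section{Sharpness of the estimates}

We prove Theorem \ref{sharp}. Majorize the characteristic function of $[-1,1]$ by a Schwartz function with compactly supported Fourier transform. Fourier inversion then gives the standard inequality
\begin{equation}\label{sublevel}
\int_{\{|f|\le\ve\}}\eta\,dx\le C\ve\int_{|\la|\le C/\ve}\Big|\int e^{i\la f}\eta\,dx\Big|\,d\la\qquad(\eta\ge0),
\end{equation}
in any dimension and with an absolute constant $C$.

\smallskip
(a) We work in adapted coordinates $y$, which exist by \cite{IM-ada}. Suppose first that the principal face is compact. By \cite[Theorem 1.3]{IM}, for $\eta$ of small support, $\la^{1/h}(\log\la)^{-\nu}\int e^{i\la\phi}\eta\,dx$ converges to a non-zero multiple of $\eta(0)$. So we may take $w=0$.

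If the principal face is unbounded, then $\nu=0$ by \cite[Lemma 1.5]{IM}, and $h\ge2$ is an integer. After permuting the coordinates, all Taylor terms of $\phi$ are divisible by $y_2^h$. Let $T$ be the Taylor polynomial of degree $N$, and put $w:=(T-\phi)\chi(y/r)$, with $\chi$ as in Section 2. Then $\|w\|_{C^N}=O(r)$, and $\phi+w=T=O(|y_2|^h)$ near $0$. For $\eta\ge0$ with $\eta(0)>0$ and $f=\phi+w$, the left-hand side of \eqref{sublevel} is at least $c\ve^{1/h}$. Hence the oscillatory integral is not $o(\la^{-1/h})$.

\smallskip
(b) The roots of $\phi$ away from the origin are simple, so the coordinates are adapted \cite{IM-ada}. Hence $h=ml/(m+l)\in[m-1,m)$, and \eqref{NM} gives $k=m-1$ and $N=l$. The function $w:=-x_1^l\chi(x/r)$ satisfies $\|w\|_{C^{l-1}}=O(r)$, and $\phi+w=x_2^m$ near $0$. The sublevel sets of this phase have measure at least $c\ve^{1/m}$. Since $1/m<1/h<1$, this is incompatible with \eqref{mainest} and \eqref{sublevel}. The choice $l=m(m-1)$, $m\ge3$, gives $h=m-1$. \qed

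\section{Hypersurfaces in higher dimensions}

\subsection{The case of at most two vanishing principal curvatures}

We prove Corollary \ref{corank}. Integration by parts reduces us to $\xi=\la(a,1)$, with $|\la|\ge1$ and $a\in\RR^n$ as small as we please. Let $\phi_a(x')$ be the critical value of $x''\mapsto\phi(x)+a\cdot x$ near $0$. It depends smoothly on $(x',a)$, and equals $\phi_0(x')$ for $a=0$.

Stationary phase with parameters (see \cite[Theorem 7.7.6]{Ho}) gives
$$
J(\xi)=|\la|^{-\frac{n-2}2}\int_{\RR^2}e^{i\la\phi_a(x')}\eta_{a,\la}(x')\,dx'+O(|\la|^{-n}),
$$
where the $\eta_{a,\la}$ are bounded in $C^2$ and supported in a small neighborhood of $0$. Apply Theorem \ref{main} to $\phi_0$, with $w=\phi_a-\phi_0$ near the origin. \qed

\subsection{The case $n=3$}

We prove Theorem \ref{three}. Let $\psi$ be even, and write $z=x_3$. Let $\bar\eta(v,z)$ be the mean of $\eta(\cdot,\cdot,z)$ over the circle $x_1^2+x_2^2=v$. This function is smooth for $v\ge0$. Two integrations by parts give, for $|\la z|\ge1$,
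$$
\int e^{i\la z(x_1^2+x_2^2)}\eta\,dx_1dx_2=\pi\int_0^\infty e^{i\la zv}\bar\eta(v,z)\,dv
=\frac{\pi i\,\eta(0,0,z)}{\la z}+O\big((\la z)^{-2}\big).
$$
The region $|z|<1/\la$ contributes $O(1/\la)$ to $J$, and $\eta(0,0,z)=\eta(0)+O(|z|)$. Since $\psi$ is even, we obtain, uniformly in $t\in\RR$,
\begin{equation}\label{hilbert}
J(0,0,\la t,\la)=-\frac{2\pi\eta(0)}\la\int_{1/\la}^1e^{i\la\psi(z)}\sin(\la tz)\,\frac{dz}z+O\Big(\frac1\la\Big).
\end{equation}
Taking $t=0$ gives the first assertion.

Choose $0<b_j\le1/4$ successively, and put
$$
a_j:=b_j^4,\qquad t_j:=a_j^j,\qquad\la_j:=a_j^{-j-1}.
$$
We take the $b_j$ so small that $4b_{j+1}<a_j$ and $\omega(\la_j)\le j^{-2}\log\la_j$. Let $\zeta\in C_0^\infty([-2,2])$ be real, even, and equal to $1$ on $[-1,1]$. Define
$$
\psi(z):=\sum_{j\ge1}t_j|z|\big(\zeta(z/b_j)-\zeta(2z/a_j)\big).
$$
The terms have disjoint supports, and the $i$-th derivative of the $j$-th term is $O(a_j^{j-i})$. So $\psi$ is smooth and flat at $0$. On $[a_j,b_j]$ it equals $t_jz$.

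Take $\la=\la_j$ and $t=t_j$ in \eqref{hilbert}, so that $\la t=1/a_j$. The range $z<a_j$ contributes at most $1$ to the integral, and the range $z>b_j$ at most $\log(1/b_j)$. The remaining range contributes
$$
\frac1{2i}\int_{a_j}^{b_j}\big(e^{2iz/a_j}-1\big)\frac{dz}z=\frac{3i}2\log\frac1{b_j}+O(1).
$$
The modulus of the integral is therefore at least
$$
\frac12\log\frac1{b_j}-O(1)=\frac{\log\la_j}{8(j+1)}-O(1)\ge\frac{j^2\,\omega(\la_j)}{8(j+1)}-O(1).
$$
This proves the second assertion. \qed

\subsection{The case $n\ge4$}

We prove Theorem \ref{poly}. Let $m$ be the largest even integer with
\begin{equation}\label{mchoice}
m\le\tfrac12(n+1)(n-3),
\end{equation}
and let $K>2n$ be even. Put $u_j:=x_j-x_1^j$ for $2\le j\le n$, and
$$
g:=|u|^2-x_1^K,\qquad\phi:=g^m+x_1^{Km},\qquad\frac1h:=\frac1{Km}+\frac{n-1}{2m}.
$$
As $K\to\infty$, $h$ tends to $2m/(n-1)$. This limit equals $4/3$ if $n=4$. In general $2m\ge(n+1)(n-3)-3$, so the limit is at least $n-1-\frac7{n-1}$, which exceeds $n-3$ for $n\ge5$. Fix $K$ so large that $h>n-3$. In particular, $h>1$.

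\smallskip
(a) The change of variables $x\mapsto(x_1,u)$ preserves volume. In the new variables, $\phi$ is homogeneous of degree $1$ for the weights $\frac1{Km},\frac1{2m},\dots,\frac1{2m}$, whose sum is $1/h$. It is positive away from $0$. This gives the formula for $|\{\phi\le\ve\}|$. By Euler's relation, $\phi$ has no critical point other than $0$. A dyadic decomposition and one integration by parts in each annulus give
$$
|J(0,\la)|\le C\sum_{l\ge0}2^{-l/h}(1+2^{-l}|\la|)^{-1}\le C|\la|^{-1/h}.
$$

\smallskip
(b) For small $\tau>0$, let $T_\tau(x_1)=\sum_{j=0}^nc_j\tau^{Km-j}x_1^j$ be the Taylor polynomial of degree $n$ of $x_1^{Km}$ at $\tau$. The $c_j$ are independent of $\tau$. Consider the affine function
$$
\ell_\tau(x):=c_0\tau^{Km}+\sum_{j=1}^nc_j\tau^{Km-j}x_j .
$$
It satisfies
\begin{equation}\label{diff}
\phi-\ell_\tau=g^m+\big(x_1^{Km}-T_\tau(x_1)\big)-\sum_{j=2}^nc_j\tau^{Km-j}u_j .
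\end{equation}
Put $a:=K/2-n>0$ and $\ve:=\tau^{Km+a}$, and let
$$
E_\tau:=\big\{x:\ |x_1-\tau|\le\tau^{1+\frac a{n+1}},\ \ |g(x)|\le\tau^{K+\frac am}\big\}.
$$
On $E_\tau$ we have $x_1\sim\tau$ and $|u|\sim\tau^{K/2}$. Each of the three terms in \eqref{diff} is therefore $O(\ve)$, and
\begin{equation}\label{close}
|\phi-\ell_\tau|\le C\ve\qquad\text{on }E_\tau .
\end{equation}

For fixed $x_1$, the vector $u$ ranges over a spherical shell in $\RR^{n-1}$ of volume comparable to $\tau^{K(n-3)/2}\,\tau^{K+a/m}$. Hence
$$
|E_\tau|\sim\tau^{\frac{Km}h+a\kappa},\qquad\kappa:=\frac1{n+1}+\frac1m .
$$
By \eqref{mchoice},
$$
\frac1h-\kappa=\frac1{Km}+\frac{n-3}{2m}-\frac1{n+1}>0 .
$$
Thus
\begin{equation}\label{big}
|E_\tau|\sim\ve^{1/h_1},\qquad\text{where}\quad\frac1{h_1}:=\frac{Km/h+a\kappa}{Km+a}<\frac1h .
\end{equation}

Suppose that $J(\xi)=O(|\xi|^{-\gamma})$. We may assume that $\gamma<1$. The sets $E_\tau$ shrink to the origin, so \eqref{sublevel} with $f=\phi-\ell_\tau$, together with \eqref{close}, gives $|E_\tau|\le C\ve^\gamma$. By \eqref{big}, $\gamma\le1/h_1$. \qed

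\subsection{The maximal operator}

We prove Corollary \ref{maximal}, for the polynomial just constructed. Since $n\ge5$, we have $h>2$ and $m\ge6$.

First, $D^2\phi(x)\ne0$ for every $x\ne0$. If $g(x)\ne0$, keep $x_1$ fixed and differentiate twice along a unit vector of $\RR^{n-1}$ orthogonal to $u$. The result is $2mg^{m-1}\ne0$. If $g(x)=0$, then $x_1\ne0$, and $D^2\phi(x)=D^2(x_1^{Km})\ne0$.

Now let $H$ be a hyperplane, and consider a point of $S\cap H$. Unless this point is $(0,1)$ and $H$ is tangent to $S$ there, the signed distance to $H$ has a non-vanishing derivative of order one or two along $S$. Its sublevel sets near this point then have measure $O(\ve^{1/2})$. In the exceptional case the distance equals $\phi$, whose sublevel sets have measure $c\ve^{1/h}$. In both cases $\dist(\cdot,H)^{-1/p}$ is locally integrable for $p>h$.

To show that $\M$ is unbounded, consider the linear form
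$$
\Pi(X):=X_{n+1}-\nabla\ell_\tau\cdot(X_1,\dots,X_n).
$$
It satisfies $\Pi(x,1+\phi(x))=c_\tau+(\phi-\ell_\tau)(x)$, where $c_\tau:=1+\ell_\tau(0)\to1$ as $\tau\to0$. Let $f$ be the characteristic function of $\{|X|\le10,\ |\Pi(X)|\le2C\ve\}$, with $C$ as in \eqref{close}. Then $\|f\|_p\le C'\ve^{1/p}$.

If $|X-(0,1)|\le1/4$ and $\tau$ is small, then $t:=\Pi(X)/c_\tau$ lies in $[1/2,2]$. For this $t$ and $x\in E_\tau$,
$$
\big|\Pi\big(X-t(x,1+\phi(x))\big)\big|=t\,|(\phi-\ell_\tau)(x)|\le2C\ve .
$$
So $\M f\ge c|E_\tau|$ on a fixed ball. If $\M$ is bounded on $L^p$, then \eqref{big} gives $\ve^{1/h_1}\le C\ve^{1/p}$ as $\ve\to0$. This forces $p\ge h_1$. \qed

\section{Appendix: Proof of Lemma \ref{frames}}

We begin with one step of Varchenko's algorithm. Let $g\in\K$, and let $(y,s)$ satisfy (F1). Suppose that the principal part $P$ vanishes to order $\mu\ge h$ at a real point $v\ne0$. We claim that there are coordinates $z$ such that
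\begin{equation}\label{step}
\begin{gathered}
\text{for all $\si>s$ close to $s$, the $\si$-principal part of $g$}\\
\text{is a multiple of }z_1^{e-\mu s}z_2^\mu .
\end{gathered}
\end{equation}

At a point $(0,v_2)\ne0$, the order of vanishing of $P$ is
$$
e-Bs\le h(1+s)-(k+1)s<h.
$$
Hence $v_1\ne0$. By homogeneity, $v_2$ is a root of $P(v_1,\cdot)$ of multiplicity $\mu$.

If $s$ is an integer, put $z:=(y_1,y_2-v_2v_1^{-s}y_1^s)$. This preserves weighted degrees and moves $v$ to the axis $z_2=0$.

If $s$ is not an integer, then already $v_2=0$, and we put $z:=y$. Indeed, suppose that $v_2\ne0$. Then $P$ is not a monomial, so $s$ is rational, with denominator $q\ge2$. The exponents of $y_2$ in $P$ are congruent modulo $q$. The non-zero roots of $P(v_1,\cdot)$ therefore come in groups of $q$ with equal multiplicities. This gives $B\ge2\mu\ge2h$, whereas $B\le e/s<2h$ because $s>1$.

In either case, the term of lowest $z_2$-degree in the $s$-principal part is a multiple of $z_1^{e-\mu s}z_2^\mu$. This proves \eqref{step}.

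\smallskip
(a) Consider all pairs $(y,s)$ which satisfy (F1) and for which $s$ is an integer or $P$ is not a monomial. Since the order of $g$ exceeds $k$, one such pair is obtained from $s=1$ and a generic linear change of coordinates. By \eqref{bounds}, $s$ is bounded and has denominator at most $2h$. So we can choose a pair with $s$ maximal.

Suppose that (F2) fails for this pair. Then \eqref{step} holds with some $\mu\ge k+1$. Increase $\si$ until, for the first time, $\si$ is an integer or the $\si$-principal part ceases to be a multiple of $z_1^{e-\mu s}z_2^\mu$. At this value of $\si$, the principal part still contains that monomial, so (F1) holds. Thus $(z,\si)$ is one of our pairs, contrary to the maximality of $s$. Hence $(y,s)$ is a frame.

\smallskip
(b) For a critical frame, apply \eqref{step} with $\mu=h$. Since $e-hs=h$, the monomial is $z_1^hz_2^h$. So $\ord_\si(g;z)=h(1+\si)$ for all $\si>s$ close to $s$. Finally, the order of $g$ is at least $e/s\ge B>h$. \qed

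\end{document}
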